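# Vertex deletion to bounded rank-width: single-exponential algorithms, constant-factor approximations and polynomial kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eiben, Ganian and Kwon gave a single-exponential algorithm for deleting $k$ vertices to obtain a graph of rank-width at most 1. They asked whether deletion to rank-width at most $w$ has, for every fixed $w$, a single-exponential algorithm, an approximation algorithm and a polynomial kernel. We answer all three questions affirmatively. More generally, for every hereditary CMSO$_1$-definable class of bounded rank-width, we give a $2^{O(k)}n^5$-time algorithm, a constant-factor approximation for the weighted problem, and a polynomial kernel. All algorithms are deterministic.

## 1. Introduction

Let $\mathcal C$ be a class of graphs. A *solution* for a graph $G$ is a set $Y\subseteq V(G)$ with $G-Y\in\mathcal C$. The problem $\mathcal C$-Deletion asks whether an $n$-vertex graph has a solution of size at most $k$.

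### Previous results

Sparse target classes are well understood. In Planar $\mathcal F$-Deletion, the class $\mathcal C$ is minor-closed and has bounded treewidth. Fomin, Lokshtanov, Misra and Saurabh [11] gave a constant-factor approximation and a polynomial kernel for this problem. Single-exponential algorithms are due to them and to Kim et al. [19]. Gupta et al. [15] gave a deterministic constant-factor approximation. For the weighted problem, Włodarczyk [28] gave a randomized constant-factor approximation, and Agrawal et al. [1] gave a deterministic $O(\log^2 n)$-approximation.

For deletion to rank-width at most $w$, the best results we know of are the following.

* For $w=1$, the class of distance-hereditary graphs, there is a $37^k n^{O(1)}$ algorithm by Eiben, Ganian and Kwon [10], a polynomial kernel by Kim and Kwon [18], and an $O(\log^3 n)$-approximation by Agrawal et al. [1]. Ahn, Kim and Lee [2] obtained a constant factor for the subclass of ptolemaic graphs, as a step towards the distance-hereditary case.
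* For $w\ge2$, Kanté, Kim, Kwon and Paul [17] observed that the problem is fixed-parameter tractable by a logical meta-theorem. As noted in [10], even a running time of $2^{2^{O(k)}}n^{O(1)}$ was open. That paper asks for a single-exponential algorithm, a polynomial kernel and an approximation algorithm.

### New results

CMSO$_1$ is monadic second-order logic with quantification over vertices and vertex sets, and with modular counting. A class is *hereditary* if it is closed under vertex deletion.

**Theorem 1.** *Let $\mathcal C$ be a nonempty hereditary CMSO$_1$-definable class of bounded rank-width. There are deterministic algorithms that*

* **(a)** *find a solution of size at most $k$, or report that none exists, in time $2^{O(k)}n^5$;*
* **(b)** *given nonnegative rational vertex weights, find in polynomial time a solution whose weight is within a constant factor of the minimum;*
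* **(c)** *transform $(G,k)$ in polynomial time into an equivalent instance of $\mathcal C$-Deletion of size $k^{O(1)}$.*

*The hidden constants depend only on $\mathcal C$.*

Every vertex-minor-closed class of bounded rank-width has finitely many excluded vertex-minors [25, 26], and is therefore CMSO$_1$-definable [9]. So Theorem 1 applies to rank-width at most $w$ and to linear rank-width at most $w$, for every $w$. By the grid theorem for vertex-minors [13], it applies to the class excluding any finite family of vertex-minors that contains a circle graph. This is the dense analogue of Planar $\mathcal F$-Deletion.

To our knowledge, (b) is new even for distance-hereditary graphs. The theorem also covers Planar $\mathcal F$-Deletion itself, where (b) makes the weighted approximation of [28] deterministic.

The form of each bound is optimal under standard assumptions. For infinite $\mathcal C$, there is no $2^{o(k)}n^{O(1)}$ algorithm under ETH [21], and the problem is APX-hard [24]. The degree of the kernel must depend on $\mathcal C$ unless NP $\subseteq$ coNP/poly [14]. Our constants are very large, and we do not optimize them. Our kernel need not be a subgraph of the input, and it may increase the parameter polynomially.

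### Method

In the sparse setting, once a graph has no large protrusion, every solution touches a constant fraction of the edges [11]. This fails for dense targets, where degrees say little about solutions.

Our first idea is to replace the degree of a vertex by the number of *teaching sets* that contain it. These are constant-size sets that distinguish the neighborhoods of vertices from one another. We compute them after restricting all neighborhoods to a pseudorandom vertex set. This yields a probability distribution that gives constant mass to an optimal solution (Sections 3 and 4).

Our second idea is a dense substitute for connected components, which low-rank cuts rarely split (Section 5). It decomposes the graph outside a known solution into *petals*. There may be exponentially many kinds of petal. However, after any small solution is deleted, the relevant information about them can be reconstructed from polynomially many counts. This gives the kernel (Section 6).

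We borrow several tools. Lists of protrusions that every solution hits often, and their use for weighted problems, come from [28]. Near-protrusions and branching on sorted weights appear in [11]. Titanic sets are due to Robertson and Seymour, and our use of them follows [16, 22]. Teaching sets come from learning theory [6, 20]. Our use of flips is related to [4, 5].

## 2. Preliminaries

Fix $\mathcal C$, a sentence $\varphi$ defining it, and an integer $w\ge1$ bounding its rank-width. The empty graph belongs to $\mathcal C$. A *modulator* of $G$ is a set $Y$ such that $G-Y$ has rank-width at most $w$. Every solution is a modulator. The notation $\mathrm{poly}(\cdot)$ denotes a polynomial depending only on fixed constants.

### Cut-rank

For disjoint $A,B\subseteq V(G)$, let $\rho_G(A,B)$ be the rank over $\mathbb F_2$ of the $A\times B$ adjacency matrix. The *cut-rank* of $A$ is $\rho_G(A)=\rho_G(A,V(G)\setminus A)$. It is symmetric and submodular [27], so

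$$\rho(A\cup B)+\rho(A\cap B)\le\rho(A)+\rho(B),\qquad \rho(A\setminus B)+\rho(B\setminus A)\le\rho(A)+\rho(B).\tag{1}$$

Two vertices of $A$ are in the same *class* of $A$ if they have the same neighbors outside $A$. The number of classes is between $\rho(A)$ and $2^{\rho(A)}$. If $A$ and $B$ are disjoint, then each class of $A$ is complete or anticomplete to each class of $B$.

A *decomposition* of $G$ is a rooted tree whose leaves are the vertices of $G$ and whose internal nodes each have two children. We write $V_a$ for the set of leaves at or below a node $a$. The width of the decomposition is $\max_a\rho(V_a)$. The *rank-width* $\mathrm{rw}(G)$ is the minimum width, taken to be 0 for the empty graph. It does not increase under vertex deletion.

An *$r$-protrusion* is a nonempty set $P$ with $\rho_G(P)\le r$ and $\mathrm{rw}(G[P])\le r$.

### Types

Fix $q\ge1$ that is at least the quantifier rank of $\varphi$. Consider graphs whose vertices are colored from a fixed finite set. Two such graphs have the same *type* if they satisfy the same CMSO$_1$ sentences of quantifier rank at most $q$ that use only the moduli of $\varphi$. There are finitely many types, and each is definable by a sentence. We use two standard facts.

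**(F1) Replacement** [7]. Let $J$ be an induced subgraph of a colored graph $B$. Suppose that for each color $c$ there is a set $N_c\subseteq V(B)\setminus V(J)$ that is the neighborhood outside $J$ of every vertex of $J$ with color $c$. Replace $J$ by a colored graph of the same type, attached by the same rule. Then the type of $B$ does not change. In particular, its membership in $\mathcal C$ does not change.

**(F2) Algorithms** [7, 8, 16]. For fixed $r$, in time $O(n^3)$ one can find a decomposition of width at most $r$ or report that none exists. On colored graphs of rank-width at most $r$, one can test a fixed CMSO$_1$ formula with free set variables and find a satisfying assignment of minimum total vertex weight. This takes time $O(n^3)$ plus $O(n)$ additions and comparisons of weights.

### VC-dimension

The *trace* of a set $F$ on $U$ is $F\cap U$. A family *shatters* $U$ if every subset of $U$ is the trace of a member. Its *VC-dimension* is the largest size of a shattered set. By the Sauer–Shelah lemma, a family of VC-dimension at most $d$ has at most $(|U|+1)^d$ traces on $U$. Throughout, put

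$$d=3w+3,\qquad h=d\,2^{d+1}.$$

**Lemma 2.** *Suppose $\mathrm{rw}(G)\le w$. For every $U\subseteq V(G)$ with $|U|\ge2$, there is a set $S$ with $\rho(S)\le w$ and $|U|/3\le|S\cap U|\le2|U|/3$. Moreover, the family of neighborhoods in $G$ has VC-dimension at most $d$.*

*Proof.* In a decomposition of width at most $w$, take a lowest node $a$ with $|V_a\cap U|\ge|U|/3$. Then $S=V_a$ works. The vertices on either side of this cut have at most $2^{w+2|U|/3}$ traces on $U$. If $U$ is shattered, then $2^{|U|}\le2^{w+1+2|U|/3}$, so $|U|\le d$. ∎

The next lemma is due to Chen, Cheng and Tang [6], stated in the "non-clashing" form of [20]. We include their argument.

**Lemma 3 (teaching sets).** *Let $\mathcal F$ be a family of subsets of $E$ with VC-dimension at most $d$. In time $\mathrm{poly}(|E|+|\mathcal F|)$ one can assign to each $F\in\mathcal F$ a set $\mathrm{ts}(F)\subseteq E$ of size at most $h$, such that $\mathrm{ts}(F)\cup\mathrm{ts}(F')$ meets $F\triangle F'$ whenever $F\ne F'$.*

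*Proof.* Suppose $\mathcal F$ has VC-dimension $j\ge1$. Among all nonempty subfamilies $\mathcal F'=\{F\in\mathcal F:F\cap I=J\}$ with $|I|\le j2^j$, choose a smallest one. We claim that its VC-dimension is less than $j$.

Suppose it shatters a set $Z$ of size $j$. Then $Z\cap I=\emptyset$. Also $|I|=j2^j$, since otherwise adding a condition on an element of $Z$ gives a smaller subfamily. For each $e\in I$, the family $\mathcal F$ does not shatter $Z\cup\{e\}$. So there is $Z_e\subseteq Z$ such that every $F\in\mathcal F$ with $F\cap Z=Z_e$ agrees with $J$ on $e$. Some $j$ elements of $I$ have the same $Z_e$. Replacing the conditions on these elements by $F\cap Z=Z_e$ defines a nonempty proper subfamily of $\mathcal F'$, a contradiction.

By iterating the claim, some member $F$ is the only member with its trace on some set of size at most $\sum_{j\le d}j2^j\le h$. Find such a member and set by exhaustive search, call the set $\mathrm{ts}(F)$, remove $F$, and repeat. Of any two members, the one removed first has a set distinguishing them. ∎

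## 3. Protrusions that every modulator hits often

**Theorem 4.** *For every $r$ there are $b$ and $\varepsilon>0$ with the following property. Given a nonempty graph $G$ and a partition of $V(G)$ into $N_0$ $r$-protrusions, one can compute in time $\mathrm{poly}(N_0)\,n^3$ a nonempty list of $\mathrm{poly}(N_0)$ $b$-protrusions, with repetitions allowed, such that every nonempty modulator meets at least an $\varepsilon$ fraction of the entries.*

The partition into singletons is always available. We allow other partitions in order to obtain the fixed exponent in Theorem 1(a).

### 3.1 Titanic sets

A set $P$ is *titanic* if it is not the union of three sets, possibly empty, each of cut-rank less than $\rho(P)$.

**Lemma 5.** *A set that is not titanic can be partitioned into at most three sets of smaller cut-rank. Consequently, every set of cut-rank at most $r$ can be partitioned into at most $3^r$ titanic sets.*

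*Proof.* Suppose two sets $A,B$ of the cover intersect. By (1), we can replace $A$ by $A\setminus B$, or $B$ by $B\setminus A$, without increasing its cut-rank. At most three such steps make the sets disjoint. The second statement follows by induction on $r$. ∎

**Lemma 6.** *Let $\mathrm{rw}(H)\le w$, let $\mathcal Q$ be a partition of $V(H)$ into titanic sets, and let $s\ge1$. There are at least $(|\mathcal Q|-s)/(4s)$ pairwise disjoint subfamilies of $\mathcal Q$, each having between $s+1$ and $2s$ members and a union of cut-rank at most $2w$.*

*Proof.* Assume $|\mathcal Q|>s$. We first construct a rooted binary tree $T'$ with leaf set $\mathcal Q$, such that the union of the parts below any internal node has cut-rank at most $w$.

For $P\in\mathcal Q$, call $Z\subseteq P$ *heavy* if every $Z'$ with $Z\subseteq Z'\subseteq P$ has $\rho(Z')\ge\rho(P)$. The set $P$ is heavy, and supersets within $P$ of heavy sets are heavy. Since $P$ is titanic, any three sets with union $P$ include a heavy one. By (1), for every $S\subseteq V(H)$,

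$$P\cap S\text{ heavy}\ \Rightarrow\ \rho(S\cup P)\le\rho(S),\qquad P\setminus S\text{ heavy}\ \Rightarrow\ \rho(S\setminus P)\le\rho(S).\tag{2}$$

Take a decomposition $T$ of $H$ of width at most $w$. For each $P$, choose a lowest node $a(P)$ such that $P\cap V_{a(P)}$ is heavy. If $a(P)$ is a leaf belonging to $P$, call $P$ the *owner* of that leaf. In all other cases, $P\setminus V_{a(P)}$ is heavy. Indeed, if $a(P)$ is a leaf, this set is $P$. If $a(P)$ is internal, then neither child meets $P$ in a heavy set, so the third set is heavy.

Immediately above each node $a$, insert a path with one new node for each $P$ with $a(P)=a$, and attach $P$ to its new node as a leaf. Put the owner, if there is one, lowest.

Let $x$ be an original node $c$ or a node on the path inserted above $c$. Let $\mathcal A$ be the family of parts below $x$, and suppose it is nonempty.

* If $P\in\mathcal A$, then $a(P)$ is at or below $c$, so $P\cap V_c$ is heavy.
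* If $P\notin\mathcal A$ and $a(P)$ is incomparable with $c$, then $P\setminus V_c\supseteq P\cap V_{a(P)}$ is heavy.
* If $P\notin\mathcal A$ and $a(P)$ is at or above $c$, then $P\setminus V_c\supseteq P\setminus V_{a(P)}$ is heavy. Here $P$ is not the owner of $c$, because the owner would belong to $\mathcal A$.

Starting from $V_c$, add the parts in $\mathcal A$ and remove the other parts, one at a time. Each step leaves the intersections with the other parts unchanged. By (2), $\rho(\bigcup\mathcal A)\le\rho(V_c)\le w$. Deleting the nodes with no part at or below them, and suppressing nodes with one child, gives $T'$.

Call a node of $T'$ *big* if it has more than $s$ leaves below it. Let $\ell$ be the number of big nodes with no big child. Each has at most $2s$ leaves below it, and we take these as one subfamily.

The big nodes with exactly one big child form at most $2\ell-1$ vertical paths. At most $s$ leaves hang off such a path at each node. Going along each path, greedily collect these leaves into subfamilies of size between $s+1$ and $2s$, leaving at most $s$ unused. The union of each such subfamily is a difference of two sets of cut-rank at most $w$, so its cut-rank is at most $2w$.

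If $g\ge\ell$ subfamilies are formed in total, then $|\mathcal Q|\le2sg+s(2\ell-1)\le4sg$. ∎

### 3.2 Proof of Theorem 4

We may assume $r\ge4^w$. Put

$$s=4^{4^w},\qquad m=2s\cdot2^r,\qquad b=\max\{2sr,\ d+1+2^{d+1}\}.$$

For a set $P$, choose $W_P\subseteq V(G)\setminus P$ indexing a column basis of the $P\times(V(G)\setminus P)$ adjacency matrix. Then $|W_P|=\rho_G(P)$. Every induced subgraph $G'$ containing $P\cup W_P$ satisfies

$$\rho_{G'}(Z)=\rho_G(Z)\quad\text{for all }Z\subseteq P.\tag{3}$$

**Step 1: stabilize the partition.** Start with the given partition, and apply the following rules as long as possible.

* *Split.* Replace a part that is not titanic by at most three parts of smaller cut-rank.
* *Merge.* If some collection of between $s+1$ and $2s$ parts has a union of cut-rank at most $4^w$, replace these parts by their union.

All parts keep cut-rank at most $r$. Initially and after every step, test whether each part induces a graph of rank-width at most $w$. If some part $P$ fails, output the one-entry list $(P)$ and stop. Every modulator meets $P$. Moreover, $P$ is either an initial part or a union of at most $2s$ parts that passed the test. In the latter case, joining their decompositions gives width at most $\max\{w+r,2sr\}\le b$. So $P$ is a $b$-protrusion.

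Both rules decrease the positive integer $\sum_P4^{\rho(P)}$, which is initially at most $4^rN_0$. This bounds both the number of steps and the number of parts. Merges are found by exhaustive search. Splits are found using (3), Lemma 5, and (F2) in $G[P\cup W_P]$. This graph has rank-width at most $w+r$, and "$\rho(Z)<j$" is first-order expressible for fixed $j$. Thus Step 1 takes time $\mathrm{poly}(N_0)\,n^3$.

Suppose it ends with a partition $\mathcal P$ into $N$ parts, to which neither rule applies.

**Step 2: bound the VC-dimension.** Choose one representative from each class of each part. Let $Q$ be the set of representatives, so $|Q|\le2^rN$.

Test whether the neighborhoods in $G[Q]$ shatter a set of size $d+1$. If so, that set together with $2^{d+1}$ witnessing vertices induces a graph of rank-width greater than $w$, by Lemma 2. It has at most $b$ vertices, so it is a $b$-protrusion, and every modulator meets it. Output it and stop.

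**Step 3: construct the list.** Let $p$ be the least prime with $p\ge\max\{|Q|,2m\}$, and identify $Q$ with a subset of $\mathbb Z_p$. For each $(i,j)\in\mathbb Z_p^2$, form the *sample*

$$R=\{z\in Q:\ (iz+j)\bmod p<\lfloor p/(2m)\rfloor\}.$$

For uniform $(i,j)$, the events $z\in R$ are pairwise independent and have the same probability $\xi\in[1/(4m),1/(2m)]$. So for $A'\subseteq Q$ with $|A'|\le m$ and $y\in Q\setminus A'$,

$$\Pr[y\in R\text{ and }R\cap A'=\emptyset]\ge\xi-m\xi^2\ge\frac1{8m}.\tag{4}$$

For each sample $R$, apply Lemma 3 to the family $\{N(v)\cap R:v\in Q\}$. Write $\mathrm{ts}_R(v)$ for the set assigned to $N(v)\cap R$. The output list consists of:

* for each $P\in\mathcal P$, $p^2$ copies of $P$ and $p^2$ copies of $\{z\}$ for each $z\in W_P$;
* for each of the $p^2$ samples $R$, each $v\in Q$ and each $z\in\mathrm{ts}_R(v)$, one copy of $\{z\}$.

Its length is at most $p^2N(1+r+2^rh)$.

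**Analysis.** Let $Y$ be a nonempty modulator. Call a part $P$ *touched* if $Y$ meets $P\cup W_P$. Let $t\ge1$ be the number of touched parts.

By (3), untouched parts remain titanic in $G-Y$. For each touched $P$, partition $P\setminus Y$ into at most $3^r$ sets that are titanic in $G-Y$. Apply Lemma 6 to the resulting partition of $G-Y$, and discard every subfamily that contains a piece of a touched part. The number $g$ of remaining subfamilies satisfies $g\ge(N-t-s)/(4s)-3^rt$. Since $t\ge1$, this gives

$$N\le4sg+6s\,3^rt.\tag{5}$$

Let $A$ be the union of a remaining subfamily. Then $\rho_{G-Y}(A)\le2w$, so $A$ has at most $4^w$ classes in $G-Y$. The merge rule does not apply, so $\rho_G(A)>4^w$, and $A$ has more than $4^w$ classes in $G$. Hence there are $u,v\in A$ with

$$\emptyset\ne\big(N(u)\triangle N(v)\big)\setminus A\subseteq Y.\tag{6}$$

Since $A$ is a union of parts, replacing $u$ and $v$ by their representatives does not change their neighborhoods outside $A$. So assume $u,v\in Q$. The set in (6) is a union of classes of parts outside $A$, so it contains some $y\in Q$.

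We have $|A\cap Q|\le m$. By (4), at least $p^2/(8m)$ samples $R$ contain $y$ and avoid $A$. For each of them, the traces $N(u)\cap R$ and $N(v)\cap R$ are distinct and differ only on $Y$. Therefore $\mathrm{ts}_R(u)\cup\mathrm{ts}_R(v)$ meets $Y$.

Different subfamilies give disjoint pairs $\{u,v\}$, and hence different list entries. Each touched part gives $p^2$ further entries that meet $Y$. In total, $Y$ meets at least $p^2(t+g/(8m))$ entries. By (5), this is a constant fraction of the list. ∎

## 4. Approximation and branching

**Lemma 7.** *For every $r$ there is an integer $\alpha\ge1$ with the following property. Given $G\notin\mathcal C$, nonnegative rational weights $\omega$, and a partition of $V(G)$ into $N_0$ $r$-protrusions, one can compute in polynomial time a probability distribution $\mu$ on $V(G)$ such that*

$$\mu(Y^*)\ge1/\alpha\quad\text{for some minimum-weight solution }Y^*.$$

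*The encoding length of $\mu$ is polynomial in $n$, independently of $\omega$. For unit weights, the running time is $\mathrm{poly}(N_0)\,n^3$.*

*Proof.* Scale $\omega$ to integers, and give the $i$-th vertex the perturbed weight $2^{n+1}\omega(v_i)+2^i$. Distinct sets have distinct perturbed weights. Let $Y^*$ be the solution of least perturbed weight. It also has minimum $\omega$-weight, and it is a nonempty modulator.

Compute the list from Theorem 4. For each entry $P$, color the vertices of $P$ by their classes, using at most $2^b$ colors. For each attainable type, use (F2) to find the set $S\subseteq P$ of least perturbed weight such that $G[P\setminus S]$ has that type. Let $\mathcal S_P$ be the family of nonempty sets found. Its size is at most a constant $c$, the number of types. It contains $P$, since the empty graph has a type of its own.

If $Y^*$ meets $P$, then $Y^*\cap P\in\mathcal S_P$. Otherwise, (F1) would let us exchange $Y^*\cap P$ for a set of smaller perturbed weight and still have a solution.

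Define $\mu$ by choosing a uniform list entry $P$, then a uniform $S\in\mathcal S_P$, and then a uniform vertex of $S$. Then $\mu(Y^*)\ge\varepsilon/c$. The probabilities have a common denominator of $O(n\log n)$ bits and can be computed explicitly within the stated time. ∎

**Proof of Theorem 1(b).** We use the local-ratio method [3]. While the current graph is not in $\mathcal C$, do the following.

1. Compute $\mu$ by Lemma 7, using the current weights and the partition into singletons.
2. Replace $\omega$ by $\omega-\delta\mu$, where $\delta\ge0$ is the largest value that keeps all weights nonnegative.
3. Delete a vertex whose weight is now zero.

There are at most $n$ rounds, and the deleted vertices form a solution.

In each round, the weight of the set $Y^*$ from Lemma 7 drops by at least $\delta/\alpha$. Deleting a vertex cannot increase the optimum, since $\mathcal C$ is hereditary. So the optimum drops by at least $\delta/\alpha$, and the sum of all the values $\delta$ is at most $\alpha\cdot\mathrm{opt}$. The total weight subtracted in a round is $\delta$, and every deleted vertex has had all its weight subtracted. Hence the output has original weight at most $\alpha\cdot\mathrm{opt}$.

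Finally, $\mu$ is proportional to an integer vector $z$ with $\mathrm{poly}(n)$ bits, and the update has the form $\omega-(\omega(v)/z(v))z$. So the common denominator of the weights grows by only $\mathrm{poly}(n)$ bits per round. ∎

**Proposition 8.** *For fixed $r$, given a partition of $V(G)$ into $N_0$ $r$-protrusions, one can find a solution of size at most $k$, or report that none exists, in time $2^{O(k)}\mathrm{poly}(N_0)\,n^3$.*

*Proof.* If $G\in\mathcal C$, return the empty set. Otherwise compute $\mu$ for unit weights, and sort the vertices by nonincreasing $\mu$. The distribution $\mu$ is a convex combination of uniform distributions on prefixes of this order. So $Y^*$ contains at least a $1/\alpha$ fraction of some nonempty prefix. In particular, for some $i\ge1$ it contains $i$ of the first $\min\{\alpha i,n\}$ vertices.

Branch over all $1\le i\le k$ and all $i$-subsets $S$ of these first vertices, and recurse on $(G-S,k-i)$. The restricted partition still consists of $r$-protrusions.

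For each $i$ there are at most $\binom{\alpha i}{i}\le(3\alpha)^i$ branches. So the size of the recursion tree satisfies $f(k)\le1+\sum_{i=1}^k(3\alpha)^if(k-i)$. By induction, $f(k)\le(9\alpha)^k$. ∎

With the partition into singletons, this already gives time $2^{O(k)}n^{O(1)}$, with an exponent depending on $w$.

## 5. Petal decompositions

### 5.1 Atoms

Let $H$ be a graph and $A\subseteq V(H)$. A *flip* of $A$ is specified by a symmetric $0/1$ function $\beta$ on pairs of classes of $A$. It is the graph obtained from $H[A]$ by complementing the adjacency of distinct $u\in K$ and $v\in L$ whenever $\beta(K,L)=1$. Here $K=L$ is allowed.

Two vertices are in the same *atom* of $A$ if they lie in the same connected component of every flip. If $\rho_H(A)\le2w$, there are only boundedly many flips, and the atoms can be computed in time $O(n^2)$.

**Lemma 9.** *There is $\gamma=\gamma(w)$ with the following property. If $\rho_H(A)\le2w$, then in time $O(n^2)$ one can label $A$ with at most $\gamma$ labels so that the label of a vertex determines its class, and the adjacency of vertices in different atoms depends only on their labels.*

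*Proof.* A *cell* is a nonempty intersection of a class and an atom. A vertex $v\in A$ is complete or anticomplete to every cell in another atom, because some flip puts $v$ and that atom in different components.

Call a class *small* if it meets at most two atoms, and *large* otherwise. We claim that for large classes $K$ and $L$, possibly equal, all pairs $u\in K$, $v\in L$ in different atoms have the same adjacency.

For $i\in\{0,1\}$, let $p_i(v)$ list the components containing $v$ in all flips with $\beta(K,L)=i$. The point $(p_0(v),p_1(v))$ identifies the atom of $v$. Consider distinct $u\in K$ and $v\in L$. If they are adjacent, then $p_0(u)=p_0(v)$. If they are nonadjacent, then $p_1(u)=p_1(v)$. So every point of $K$ shares a coordinate with every point of $L$.

Take two distinct points of $K$. If they differed in both coordinates, then $L$ would have at most two points. So they agree in exactly one coordinate, say $p_i$. All points of $L$ must then share this value of $p_i$. Applying the same argument to two points of $L$ shows that all points of $K$ share it too. Vertices $u\in K$ and $v\in L$ in different atoms therefore differ in $p_{1-i}$, which determines their adjacency. This proves the claim.

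Let the label of $v$ record its class, its cell if that class is small, and the set of cells of small classes in which $v$ has a neighbor. There are at most $2\cdot4^w$ such cells, so the number of labels is bounded. For two vertices in different atoms, the first paragraph determines their adjacency if either class is small, and the claim determines it otherwise. ∎

A separator of size $w$ meets at most $w$ disjoint connected sets. The next lemma is the analogue for cut-rank.

**Lemma 10.** *Let $S,S'\subseteq V(H)$ be disjoint with $\rho_H(S,S')\le w$. Let $A_1,\dots,A_m$ be disjoint subsets of $S\cup S'$, with classes and atoms taken in $H$. For all but at most $2w+4^w$ indices $i$, each atom of $A_i$ is contained in $S$ or in $S'$.*

*Proof.* Let $B$ be the $S\times S'$ adjacency matrix, and let $B[I,J]$ be a largest nonsingular submatrix, empty if $B=0$. Then $B[u,v]=B[u,J]\,B[I,J]^{-1}B[I,v]$. Put $R=I\cup J$ and $\sigma(v)=N_H(v)\cap R$. Thus $|R|\le2w$, and there is a function $f$ with $B[u,v]=f(\sigma(u),\sigma(v))$ for all $u\in S$ and $v\in S'$.

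Ignore the at most $2w$ sets $A_i$ that meet $R$. In the remaining sets, $\sigma$ is constant on each class. Call a class *split* if it meets both $S$ and $S'$. Call a remaining set *exceptional* if, for some value of $\sigma$, it is the only remaining set with a split class of that value. At most $4^w$ sets are exceptional.

Let $A_i$ be a remaining set that is not exceptional, and let $K,L$ be split classes of $A_i$. Another remaining set has a split class $L'$ with $\sigma(L')=\sigma(L)$. The class $K$ is complete or anticomplete to $L'$, and both classes meet both sides. Hence

$$f(\sigma(K),\sigma(L))=f(\sigma(L),\sigma(K)).\tag{7}$$

For arbitrary classes $K,L$ of $A_i$, set $\beta(K,L)=\beta(L,K)=f(\sigma(K),\sigma(L))$ whenever $K$ meets $S$ and $L$ meets $S'$. Set all other values to 0. A value is prescribed twice only when both classes are split, and then (7) shows that the prescriptions agree. The resulting flip has no edge between $A_i\cap S$ and $A_i\cap S'$. So no atom meets both. ∎

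### 5.2 The decomposition

**Theorem 11.** *Given $G$, an integer $k\ge1$ and a modulator $X$, put $\kappa=|X|+k$. In time $\mathrm{poly}(\kappa)\,n^4$ one can compute:*

* *a partition of $V(G)\setminus X$ into sets called petals, of which at most $\mathrm{poly}(\kappa)$ singletons are declared special and the rest ordinary;*
* *a labeling $\lambda$ of $V(G)\setminus X$ with $\mathrm{poly}(\kappa)$ labels, at most $\gamma$ of which occur in any one petal;*
* *a symmetric $0/1$ matrix $M$ such that vertices $u,v$ in different petals are adjacent exactly when $M[\lambda(u),\lambda(v)]=1$.*

*Moreover, for every modulator $Y$ with $|Y|\le k$, the set $X'=X\setminus Y$ satisfies:*

* **(A1)** *$\rho_G(C,X')\le3w$ for every petal $C$;*
* **(A2)** *the family of sets $N(v)\cap X'$, over all $v$ in ordinary petals, has VC-dimension at most $d$.*

*Proof.* Let $H=G-X$, which we may assume is nonempty, and compute a decomposition $T$ of $H$ of width at most $w$. Write $T_a$ for the subtree rooted at $a$. A *region* is a subtree $T_a$, or $T_a-T_{a'}$ with $a'$ a proper descendant of $a$. Its *vertex set* is $V_a$ or $V_a\setminus V_{a'}$, respectively, and has cut-rank at most $2w$ in $H$. Compute the atoms, in $H$, of the vertex sets of all $O(n^2)$ regions.

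**Marking for (A1).** Consider each $U\subseteq X$ of size $3w+1$. Call a region *$U$-bad* if one of its atoms $C$ has $\rho_G(C,U)=|U|$. Put $m=k+2w+4^w+1$.

*Claim. If there are $m$ disjoint $U$-bad regions, then every modulator $Y$ with $|Y|\le k$ meets $U$.*

Suppose $Y$ avoids $U$. By Lemma 2, $G-Y$ has a cut $(S,S')$ of rank at most $w$ with more than $w$ vertices of $U$ on each side. More than $2w+4^w$ of the regions have vertex sets avoiding $Y$. Apply Lemma 10 to these sets and to $(S\setminus X,S'\setminus X)$. We obtain an atom $C$ with $\rho_G(C,U)=|U|$ that lies on one side, say in $S$. The columns of the $C\times U$ matrix are independent, so $\rho_G(C,U\cap S')=|U\cap S'|>w$. This contradiction proves the claim.

Repeatedly choose a $U$-bad region whose top node is deepest, and discard all $U$-bad regions containing that node. The chosen regions are disjoint, and their top nodes hit all $U$-bad regions. If fewer than $m$ regions are chosen, mark their top nodes. Otherwise mark nothing for $U$.

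**Marking for (A2).** For each $U\subseteq X$ of size $d+1$ and each $W\subseteq U$, consider the vertices $v$ of $H$ with $N(v)\cap U=W$. If there are at most $k$ of them, mark them as leaves of $T$.

**Petals.** Mark the root, and close the marked set under least common ancestors. This at most doubles its size, so $\mathrm{poly}(\kappa)$ nodes are marked.

Deleting the marked nodes leaves $\mathrm{poly}(\kappa)$ components, and each is a region. Indeed, a component with top node $a$ is $T_a$ if $T_a$ has no marked node. Otherwise it is $T_a-T_{a'}$, where $a'$ is the least common ancestor of the marked nodes in $T_a$.

The special petals are the marked leaves. The ordinary petals are the atoms of the components. Give each special petal its own label. Label each component by Lemma 9, using disjoint label sets. Within a component, Lemma 9 shows that labels determine adjacency between different petals. In all other cases, adjacency is determined by classes, and hence by labels. This gives $M$.

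**Verification.** Let $Y$ be a modulator with $|Y|\le k$, and let $X'=X\setminus Y$.

Suppose (A1) fails for a petal $C$. Then $C$ is ordinary, and $\rho_G(C,U)=|U|=3w+1$ for some $U\subseteq X'$. So the component containing $C$ is a $U$-bad region with no marked node. Therefore at least $m$ disjoint regions were chosen for $U$. By the claim, $Y$ meets $U$, a contradiction.

Suppose the neighborhoods of vertices in ordinary petals shatter a set $U\subseteq X'$ of size $d+1$. These vertices are unmarked, so each trace on $U$ is realized by more than $k$ vertices of $H$. One of them lies outside $Y$. Thus $U$ is shattered in $G-Y$, contrary to Lemma 2. ∎

Call a set $X'\subseteq X$ *admissible* if it satisfies (A1) and (A2). A set is admissible exactly when all its subsets of size at most $d+1$ are.

For a petal $C$, let $\Lambda_C$ be its set of labels. Let $\pi_C$ be the partition of $X$ in which $x$ and $x'$ share a block when $N(x)\cap C=N(x')\cap C$.

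**Lemma 12.** *If $W$ is admissible, then each restriction $\pi_C|_W$ has at most $8^w$ blocks. The ordinary petals give at most $(|W|+1)^{3wd}$ different partitions $\pi_C|_W$.*

*Proof.* By (A1), the row space of the $C\times W$ matrix is spanned by $3w$ rows, with repetitions allowed. Two columns are equal exactly when they agree on these rows. This gives the first bound. For ordinary petals, each row has at most $(|W|+1)^d$ possible values, by (A2) and the Sauer–Shelah lemma. ∎

**Proof of Theorem 1(a).** The case $k=0$ follows from (F2). For $k\ge1$, we use iterative compression. Add the vertices one at a time, maintaining a solution of size at most $k$. If some induced subgraph has no such solution, then by heredity neither does $G$. So it suffices to solve the problem in time $2^{O(k)}n^4$, given a solution $X$ of size at most $k+1$.

Apply Theorem 11. Try every admissible $X'\subseteq X$ with $|X\setminus X'|\le k$, and put $G'=G-(X\setminus X')$. Group the ordinary petals by the pair $(\Lambda_C,\pi_C|_{X'})$. By Lemma 12, there are $\mathrm{poly}(k)$ groups.

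Let $P$ be the union of a group. Its adjacency matrix to $X'$ has at most $8^w$ distinct columns. Its adjacency matrix to the other petals has at most $\gamma$ distinct rows. Also, $G[P]$ is an induced subgraph of $G-X$. So $P$ is an $(8^w+\gamma)$-protrusion of $G'$.

These unions, the special petals and the singletons of $X'$ partition $V(G')$ into $\mathrm{poly}(k)$ protrusions. Apply Proposition 8 with budget $k-|X\setminus X'|$, and add $X\setminus X'$ to any solution found. If $G$ has a solution $Y$ of size at most $k$, then $X'=X\setminus Y$ is admissible, and that choice succeeds. ∎

## 6. The polynomial kernel

We need a reconstruction lemma. Its proof is an argument of Frankl and Pach [12].

**Lemma 13.** *Let $\mathcal F$ and $\mathcal F'$ be finite multisets of subsets of a finite set $E$, and suppose $\mathcal F$ shatters no set of size $D$. If they have the same multiset of traces on every set of size at most $D$, then $\mathcal F=\mathcal F'$.*

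*Proof.* Otherwise choose a minimal set $I$ on which their multisets of traces differ. Then $|I|>D$. For $J\subseteq I$, let $f(J)$ be the difference between the two multiplicities of the trace $J$. By minimality, $f(J)+f(J\cup\{e\})=0$ for every $e\in I\setminus J$. Since $f$ is not identically zero, it is nowhere zero. So $\mathcal F$ and $\mathcal F'$ together shatter $I$. They have the same traces on any $D$-subset of $I$, so $\mathcal F$ alone shatters that subset, a contradiction. ∎

**Proof of Theorem 1(c).** If $\mathcal C$ is finite up to isomorphism, the problem is solvable in polynomial time. Otherwise $\mathcal C$ is a hereditary class that contains infinitely many graphs and omits infinitely many. Then $\mathcal C$-Deletion is NP-hard, by the theorem of Lewis and Yannakakis [23].

It therefore suffices to transform $(G,k)$ in polynomial time into an equivalent instance of some fixed language in NP, of length $\mathrm{poly}(k)$. We call this instance the *sketch*. An NP-hardness reduction then turns the sketch into the kernel.

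We may assume $1\le k<n$. If $n>2^k$, then part (a) solves the instance in polynomial time. So assume $n\le2^k$. By part (b), we either reject or obtain a solution $X$ of size $O(k)$. Apply Theorem 11, and fix orders on $X$ and on the labels.

**Tables.** Let $C$ be a petal, and let $U\subseteq X$ have size at most $8^w$. Color each $v\in C$ by the position of $\lambda(v)$ in $\Lambda_C$, together with the positions in $U$ of its neighbors there. These colors come from a fixed finite set. Let $t$ be the number of types over this color set.

The *table* $\theta_{C,U}$ maps each type $\tau$ to the least size of a set $S\subseteq C$ such that $G[C\setminus S]$ has type $\tau$. The value is $\infty$ if there is no such set of size at most $k$. Tables are computable by (F2), and there are at most $(k+2)^t$ possible tables.

**The sketch.** Fix a constant $D$ with $2^D>(2D+1)^{3wd}$. The sketch consists of:

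1. $k$ in unary, the graph $G[X]$, and the matrix $M$;
2. the inadmissible subsets of $X$ of size at most $d+1$;
3. the label and the neighborhood in $X$ of each special petal;
4. for each label set $\Lambda$ of size at most $\gamma$, each $U\subseteq X$ of size at most $8^w$, each table $\theta$, each $W\subseteq X$ of size at most $2D$, and each partition $\pi$ of $W$, the number of ordinary petals $C$ with
$$\Lambda_C=\Lambda,\qquad\theta_{C,U}=\theta,\qquad\pi_C|_W=\pi.$$

There are $\mathrm{poly}(k)$ numbers, each at most $n\le2^k$. So the sketch has $\mathrm{poly}(k)$ bits, and it is computable in polynomial time.

We now describe a nondeterministic machine that reads the sketch, runs in time $\mathrm{poly}(k)$, and accepts exactly when $(G,k)$ is a yes-instance. With a polynomial clock on arbitrary inputs, it defines the required language in NP.

**Stage 1: reconstruct the petals.** The machine guesses $X'\subseteq X$ and uses item 2 to check that it is admissible.

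Fix $(\Lambda,U,\theta)$ with $U\subseteq X'$. Let $\mathcal F$ be the multiset of partitions $\pi_C|_{X'}$ over all ordinary petals with $\Lambda_C=\Lambda$ and $\theta_{C,U}=\theta$. Identify a partition with the set of pairs that lie in a common block. Then $\mathcal F$ is a multiset of subsets of $\binom{X'}2$.

Any $D$ pairs involve at most $2D$ vertices. By Lemma 12 and the choice of $D$, the multiset $\mathcal F$ shatters no set of $D$ pairs. By the same lemma, it has only $\mathrm{poly}(k)$ distinct members. Item 4 determines its multiset of traces on every set of at most $D$ pairs.

The machine guesses $\mathcal F$, with multiplicities in binary, and checks all these traces. By Lemma 13, only the correct guess passes. It does this for every $(\Lambda,U,\theta)$.

Define the *signature* of a petal $C$ to be

$$\big(\Lambda_C,\ \pi_C|_{X'},\ \theta_{C,U_C}\big),$$

where $U_C$ consists of the least elements of the blocks of $\pi_C|_{X'}$. By Lemma 12, $|U_C|\le8^w$. From the multiset for $(\Lambda,U,\theta)$, the machine keeps the partitions whose set of least elements is $U$. This counts every ordinary petal exactly once. The signatures of special petals are computed from item 3.

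The machine now knows the number $n_\sigma$ of petals with each signature $\sigma$. Only $\mathrm{poly}(k)$ signatures occur. From now on, each petal $C$ is colored using $U_C$.

**Stage 2: guess the effect of the deletions.** Write $\theta_\sigma$ for the table in signature $\sigma$. For each pair $(\sigma,\tau)$ with $\theta_\sigma(\tau)<\infty$, the machine guesses an integer $n_{\sigma,\tau}\ge0$. It checks that

$$\sum_\tau n_{\sigma,\tau}=n_\sigma\ \text{ for every }\sigma,\qquad |X\setminus X'|+\sum_{\sigma,\tau}n_{\sigma,\tau}\,\theta_\sigma(\tau)\le k.\tag{8}$$

Say that $Y\subseteq V(G)$ *realizes* the guess if $X\setminus Y=X'$ and, for all $\sigma$ and $\tau$, exactly $n_{\sigma,\tau}$ petals $C$ of signature $\sigma$ have $G[C\setminus Y]$ of type $\tau$.

By the definition of tables, every guess satisfying (8) is realized by a set of size at most $k$. Conversely, by Theorem 11, every solution of size at most $k$ realizes a guess that passes all checks. It remains to show that the machine can decide from the guess alone whether $G-Y\in\mathcal C$, where $Y$ is any set realizing it.

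**Stage 3: evaluate the guess.** Fix a representative $J_\tau$ of each type $\tau$. It has constant size. Since $q\ge1$, it uses the same colors as every other graph of that type.

In a petal of signature $\sigma$, the color of a vertex determines its label and its neighborhood in $X'$. So it determines all its neighbors outside the petal in $G-Y$. By (F1), we may replace the graphs $G[C\setminus Y]$, one at a time, by their representatives without changing membership in $\mathcal C$.

For a fixed pair $(\sigma,\tau)$, let $J^{(i)}$ be the colored graph formed by $i$ copies of $J_\tau$, with edges between different copies given by $M$. By (F1), the type of $J^{(i)}$ determines the type of $J^{(i+1)}$. There are $t$ types, so $J^{(i)}$ and $J^{(i+t!)}$ have the same type for all $i\ge t$.

Colors also determine adjacency from the union of these copies to the rest of the graph. So (F1) lets us reduce each $n_{\sigma,\tau}$ to a number below $t+t!$, again without changing membership in $\mathcal C$.

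The resulting graph has $\mathrm{poly}(k)$ vertices, and the machine can construct it from $G[X']$, $M$ and the guess. It belongs to $\mathcal C$ exactly when $G-Y$ does. The machine tests this by (F2), first checking that the rank-width is at most $w$ and then checking $\varphi$. It accepts if both tests succeed. ∎
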